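\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\CLE}{\mathrm{CLE}}
\newcommand{\SLE}{\mathrm{SLE}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\hcap}{hcap}

\begin{document}

\title{Bernoulli percolation on the $\CLE_4$ carpet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Miller, Sheffield and Werner characterized by axioms the curves that should be the percolation interfaces inside the carpet of a conformal loop ensemble. We prove that for $\CLE_4$ these axioms do describe the scaling limit of Bernoulli percolation on the carpet.

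Color the holes of the carpet by fair coins, and the sites of a fine triangular lattice by coins of parameter $p$. For \emph{every} $p\in(0,1)$, the interface converges in probability to a level line of the Gaussian free field associated with the colored carpet. For $p=1/2$ it is the zero level line, an $\SLE_4(-1;-1)$. The model is therefore critical for all $p$, and its scaling limit is conformally invariant and does not depend on the colors of the lattice sites. If the coins used for the holes are biased, then their majority color crosses every quadrilateral, whatever $p$ is.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{CLE background}
For $\kappa\in(8/3,4]$, the conformal loop ensemble $\CLE_\kappa$ is a conformally invariant random family of disjoint simple loops \cite{Sh,SW}. We call the closed region bounded by a loop a \emph{hole}. Removing the interiors of the holes leaves the \emph{carpet}, a random relative of the Sierpi\'nski carpet.

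In \cite{MSW}, Miller, Sheffield and Werner asked what critical percolation on this fractal looks like. They colored each hole black with probability $(1+\beta)/2$ and white otherwise, and classified the curves in the carpet that are local, conformally invariant, and separate the two colors. For $\kappa<4$ there is one such curve, in law, for each $\beta$. For $\kappa=4$ there is none unless $\beta=0$, and then there is a one-parameter family. To describe it, couple the carpet with a Gaussian free field with zero boundary values, so that white holes have height $2\lambda$ and black holes have height $-2\lambda$. The curves are the level lines $\eta_c$ of the field at heights $c\in(-\lambda,\lambda)$. Each is an $\SLE_4(\rho;-2-\rho)$, and each is a deterministic function of the colored carpet, although the holes do not touch.

This classification takes conformal invariance as an axiom. It does not show that percolation on a given carpet has a scaling limit, or that a limit would be conformally invariant. We prove both facts for $\kappa=4$.

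\subsection{Overview of the results}\label{sec:results}
Fix $p\in(0,1)$ and an integer $m\ge1$. Let $\Gamma$ be a colored $\CLE_4$ in a bounded Jordan domain $\Omega$. Call the holes of diameter at least $\eps$ \emph{obstacles}. Draw the triangular lattice of mesh $\eps/m$ in $\Omega$ and contract each obstacle to a single site, which keeps its color. Color the remaining lattice points independently, black with probability $p$ and white otherwise.

The contraction creates some faces with more than three sides, so we need a rule for ties. Black sites are connected through the faces that come from upward-pointing triangles, and white sites through the others. Given $a,b\in\partial\Omega$, let $\gamma^\eps$ be the interface from $a$ to $b$ with black on its left. Precise definitions are in Section~\ref{sec:model}.

\begin{theorem}\label{thm:main}
Let $\beta=0$. For every $p\in(0,1)$ and $m\ge 1$ there is a number $c=c(p,m)\in(-\lambda,\lambda)$ such that the following holds for every $(\Omega,a,b)$ as $\eps\to0$.
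\begin{enumerate}[(i)]
\item The interface $\gamma^\eps$ converges in probability, for the Hausdorff distance, to the level line $\eta_c$ from $a$ to $b$ determined by $\Gamma$. Each given point of $\Omega$ is on the same side of both curves with probability tending to one.
\item The probability of a black crossing between two disjoint boundary arcs converges to a conformally invariant limit in $(0,1)$.
\end{enumerate}
Moreover $c(1-p,m)=-c(p,m)$. In particular, for $p=1/2$ the limit is the zero level line, an $\SLE_4(-1;-1)$.
\end{theorem}

\begin{theorem}\label{thm:biased}
Let $\beta\in(0,1]$. For every $p\in(0,1)$ and $m\ge1$, the probability of a black crossing between two given boundary arcs tends to one as $\eps\to0$.
\end{theorem}

Together these results give the phase diagram in the $(\beta,p)$ plane: the critical set is the whole segment $\beta=0$. For $\beta=1$, the holes are simply forbidden to white paths. Theorem~\ref{thm:biased} then says that white paths do not cross the carpet, however small the density $p$ of black sites.

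\subsection{Earlier work and comments}
Phase transitions for percolation on deterministic carpets were studied in \cite{Ku,HW}. To our knowledge, no scaling limit is known there. The Edwards--Sokal coupling describes the random-cluster model as Bernoulli percolation on Potts clusters. The convergence of the random-cluster model \cite{OAI,ADHLM}, combined for $q<4$ with \cite{KL}, therefore gives scaling limits for percolation on these particular discrete carpets, at one particular value of $p$. Our carpet is the CLE itself, $p$ is arbitrary, and no discrete observable is available. The curves $\eta_c$ and the associated explorations of $\CLE_4$ were studied in \cite{WW,Le}. Another structure carried by the disjoint loops of $\CLE_4$, its conformally invariant metric, is constructed in \cite{KKMT}.

The existence of the constant $c$ plays the role of the height gap lemma of Schramm and Sheffield \cite{SS}, but our proof is different. We borrow three ideas. The law of a large loop found by a small exploration is identified by iterating explorations, as in \cite[Section~4]{SW} and \cite[Lemma~4.2]{MSW}. Continuity of crossing probabilities comes from moving one side of a quadrilateral at a time, as in \cite{SSm}. The use of an extremal constant to prove uniqueness is inspired by \cite{GM}.

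We do not treat $\kappa<4$, and we do not compute $c(p,m)$ for $p\neq1/2$.

\subsection{Outline of the paper}
Sections~\ref{sec:model}--\ref{sec:geometry} introduce the discrete exploration, its possible limits, and some conformal estimates. In Section~\ref{sec:drift} we show that every subsequential limit is an $\SLE_4(-2)$ process with a bounded, possibly random, drift. In Section~\ref{sec:crossing} we deduce that crossing probabilities are equicontinuous in the domain, and we prove Theorem~\ref{thm:biased}. Section~\ref{sec:constant} is the central step: a strong maximum principle on the space of domains shows that the drift is a constant. Theorem~\ref{thm:main} is proved in Section~\ref{sec:conclusion}.

\section{Heuristics and the discrete model}\label{sec:model}

\subsection{Why every $p$ is critical}
Explore the interface together with the holes that it touches, and map the unexplored domain to $\HH$. A step of conformal size $r$ moves the tip by $O(r)$. It also finds a macroscopic hole with probability of order $r^{8/\kappa-1}$, which is $r$ when $\kappa=4$. So the displacement caused by the lattice between two macroscopic holes is bounded, however strongly the lattice favors one color. The difficulty is to prove a law of large numbers for this displacement, since it depends on the Euclidean shape of the domain near the tip.

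\subsection{Conventions}
Constants may depend on $p$ and $m$. We take $\beta=0$ except in the proof of Theorem~\ref{thm:biased}. Boundary points are prime ends, and continuity of curves is meant in a conformal chart. For a hull $K$ in $\HH$ we write $\rad K=\sup_K|z|$, and $g_K$ for the usual normalized map. We recall from \cite[Chapter~3]{La} that
\begin{equation}\label{eq:gK}
|g_K(z)-z|\le 3\rad K,\qquad |g_K(z)-z|\le C\,\frac{(\rad K)^2}{|z|}\quad\text{if }|z|\ge2\rad K .
\end{equation}
We use Beurling's estimate in the following form. If $g$ maps a domain $P$ conformally onto $\D$ and $g(w)=0$, then each connected $E\subset P$ satisfies
\begin{equation}\label{eq:beurling}
\operatorname{diam}g(E)\le C\big(\operatorname{diam}E/\operatorname{dist}(w,\partial P)\big)^{1/2}.
\end{equation}

\subsection{The exploration}
Let $P$ be a bounded simply connected domain containing finitely many colored obstacles. Divide its boundary into two or four arcs of alternating colors. With four arcs we call it a \emph{quad}.

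The \emph{sites} are the arcs, the obstacles, and the lattice points of $P$ outside the obstacles. The \emph{edges} and \emph{faces} are the components of the open lattice edges and triangles within $P$, after removing the obstacles. A face is black if its triangle points upwards, and white otherwise. A \emph{black path} goes from black site to black site, along edges or through black faces. White paths are defined likewise. Paths of different colors are disjoint. By planar duality, a quad has either a black crossing between its black arcs or a white crossing between its white arcs.

With two arcs, the \emph{exploration} $\gamma$ starts at the junction that has black on its left, which we call the \emph{tip}. If the face in front of the tip is black, $\gamma$ follows the boundary of this face, starting along the white side, until it meets a black site. If the face is white, the colors are exchanged. The path and the obstacles that it touches are added to the boundary, and the procedure is repeated. We use the following consequences of this description.
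\begin{itemize}
\item Until it leaves an open set $V$, the curve is determined by the lattice colors and by the obstacles that meet $\overline V$.
\item After any time, the curve continues as the exploration of the remaining domain. When an obstacle is first touched, it is attached to the arc of its own color.
\item The curve does not cross a monochromatic path attached to the arc of the same color.
\item Consider a quad with arcs $I_1,\dots,I_4$ in counterclockwise order, where $I_1$ and $I_3$ are black. It has a black crossing if and only if the exploration from the corner between $I_1$ and $I_2$ reaches $I_3$ before $I_4$.
\end{itemize}
The model is invariant under lattice translations and under a reflection in a vertical line. Everything that we prove about explorations therefore applies from each of the four corners of a quad.

\subsection{States}
The curve $\gamma$ passes through the holes of diameter less than $\eps$, but it must reveal them in order to preserve the Markov property of the CLE. We therefore keep track of two sets.

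\begin{definition}
A \emph{state} at scale $\eps$ is a bounded simply connected domain $P$ with an open subset $O$, such that each point of $P\setminus O$ lies in a continuum of diameter less than $\eps$ which avoids $O$ and meets $\C\setminus P$. Its holes are those of independent colored $\CLE_4$'s in the components of $O$. We require that almost surely only finitely many of them exceed any given diameter. The state is \emph{fresh} if $O=P$.
\end{definition}

By the restriction property \cite{SW}, if we remove from a state a closed set attached to its boundary, together with the holes that meet this set, then each remaining component is a state. There is a similar property at stopping times of $\gamma$. We remove the curve and the touched obstacles from $P$, and the curve and all touched holes from $O$. Given what has been revealed, the remaining holes and lattice colors are those of the new state. This follows from the restriction property by the usual approximation of the curve by small discs, which is described in the proof of Lemma~\ref{lem:step}.

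We also use the construction of $\CLE_4$ from Brownian loop-soup clusters \cite{SW}. It shows that the holes of a state lie inside the holes of a $\CLE_4$ in $P$. Hence the following two estimates hold in a conformal chart of $P$, uniformly over all states. First, in $\D$, the largest diameter of a hole that comes within distance $\theta$ of the boundary tends to $0$ in probability as $\theta\to0$. Second, in $\HH$, by \cite[Section~4]{SW} there is $\alpha_0>0$ such that
\begin{equation}\label{eq:tail}
\P[\text{some hole meets both }B(0,1)\text{ and }\partial B(0,s)]\le Cs^{-\alpha_0}.
\end{equation}

\begin{lemma}\label{lem:empty}
For each $M$ there is $q>0$ such that, in any state, a given disc $B$ of radius $M\eps$ that meets $\C\setminus P$ is disjoint from all obstacles with probability at least $q$.
\end{lemma}

\begin{proof}
Take the soup in $O$ to be the restriction of a soup in the plane. The complement of $O$ is connected, is unbounded and meets $B$. By Beurling's estimate, the loops in $O$ that meet $2B$ and leave $3B$ have bounded mass. So with probability bounded below there is no such loop. Independently, and with positive probability, all clusters of the soup in $3B$ have diameter less than $\eps\min(1,M)$ \cite[Section~9]{SW}. On these two events every hole that meets $B$ has diameter less than $\eps$.
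\end{proof}

\section{$\SLE_4(-2)$ processes with a drift}\label{sec:sle}

A \emph{bubble} $e$ is a colored closed Jordan domain $K(e)\subset\overline\HH$ that meets $\R$ only at $0$. We write $\rad e=\rad K(e)$ and
\[
\xi(e)=g_{K(e)}(0^+)\ \text{ if $e$ is black},\qquad \xi(e)=g_{K(e)}(0^-)\ \text{ if $e$ is white},\qquad f_e=g_{K(e)}-\xi(e).
\]
Let $B$ be a Brownian motion with local time $L$ at zero. For a continuous function $A$ with $A_0=0$, consider the Loewner chain driven by
\[
2B_s-\mathrm{p.v.}\int_0^s\frac{du}{B_u}+A_{L_s}.
\]
Let $F_t$ be its Loewner map at the inverse local time $t$, translated so that the driving point is at $0$. From now on, time means local time.

During each excursion of $B$ the chain traces a bubble \cite{SW,WW}. The bubbles form a Poisson point process with intensity $dt\otimes N$. The measure $N$ is invariant under reflection in the imaginary axis combined with the exchange of colors. It is homogeneous under scaling, with $N(\rad>s)$ a finite multiple of $1/s$. Before translation, the driving point at time $t$ is $S_t+A_t$. Here $S$ is the symmetric Cauchy process obtained by summing $\xi(e)$ over the bubbles with $\rad e>\delta$ and letting $\delta\to0$. We call $A$ \emph{adapted} if, for each $t$, the bubbles after time $t$ are independent of the earlier bubbles and of $A|_{[0,t]}$ jointly.

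\begin{proposition}[{\cite[Proposition~5.3]{MSW}}]\label{prop:msw}
There is an odd bijection $c\mapsto\mu$ from $(-\lambda,\lambda)$ to $\R$ with the following properties. The level line $\eta_c$ is an $\SLE_4(\rho;-2-\rho)$ for some $\rho\in(-2,0)$, and it is a function of the colored $\CLE_4$. The path that follows $\eta_c$, and traces each hole when it first touches it, is continuous and generates the above chain with $A_t=\mu t$. Given $\eta_c$ up to a stopping time, and the holes that it has touched, the other holes form independent colored $\CLE_4$'s in the remaining components.
\end{proposition}

\begin{lemma}\label{lem:stable}
Fix $B$ and $A$. For each $k$, consider a sequence of maps $g_{K_n}-J_n$ attached to increasing times. Suppose that the following holds on bounded time intervals as $k\to\infty$.
\begin{enumerate}[(a)]
\item Each bubble $e$ is the limit of one of the terms: the times converge, $K_n$ is the filling of a set that converges to $K(e)$ for the Hausdorff distance, and $J_n\to\xi(e)$.
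\item The partial sums of the $J_n$ converge to $S+A$ in the Skorokhod topology.
\item The sum of $(\rad K_n)^2$, over the terms not matched with a bubble of radius greater than $\delta$, tends to $0$ as $k\to\infty$ and then $\delta\to0$.
\end{enumerate}
Then the compositions of the maps converge to $F_t$, in the Skorokhod sense in $t$ and locally uniformly near each point of $\overline\HH\setminus\{0\}$ that has not been swallowed.
\end{lemma}

\begin{proof}
Replace each term counted in (c) by the translation by $-J_n$. Likewise, replace the continuous chain between the bubbles of radius greater than $\delta$ by translations. The modified compositions converge by (a) and (b). Consider a trajectory that stays at distance $\theta$ from the driving point. By \eqref{eq:gK} and Loewner's equation, the errors due to the modification add up to at most $C/\theta$ times the sum of the squared radii involved. These errors are amplified by the Lipschitz constants of the remaining maps. The product of these constants is bounded uniformly in $\delta$, because a map of small radius $r$ contributes $1+O(r^2/\theta^2)$.
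\end{proof}

For $x_-<0<x_+$, let $R_t=F_t(x_+)/|F_t(x_-)|$. The difference $F_t(x_+)-F_t(x_-)$ increases. So if one of the two points is swallowed, $R$ tends to $0$ or to $\infty$ at that time. Let $v_\mu(R_0)$ be the probability that $R\to0$ when $A_t=\mu t$.

\begin{lemma}\label{lem:compare}
Fix $C_0$, and let $A$ be adapted and $C_0$-Lipschitz.
\begin{enumerate}[(i)]
\item The swallowing time of $x_+$, and the radius of the hull at this time, are finite and tight uniformly in $A$. The same holds for $x_-$.
\item If $A'\le\mu$, then $v_\mu(R_t)$ is a supermartingale and $\P[R\to0]\le v_\mu(R_0)$. The reverse statements hold if $A'\ge\mu$.
\item The probability $\P[R\to0]$ is continuous under convergence of $x_\pm$ and locally uniform convergence of $A$.
\item The function $v_\mu(x)$ takes values in $(0,1)$. It is continuous, strictly decreasing in $x$, and strictly increasing in $\mu$.
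\end{enumerate}
\end{lemma}

\begin{proof}
By Loewner's equation, adding an increasing function to $A$ decreases both $F_t(x_+)$ and $F_t(x_-)$. An $\SLE_4(\rho;-2-\rho)$ with $\rho\in(-2,0)$ hits both half-lines at arbitrarily large distances. Comparison with the drifts $\pm C_0$ gives (i). For (ii), compare with the process whose drift becomes $\mu$ after a stopping time.

By scale invariance, $v_{\pm C_0}(x)$ tends to $1$ as $x\to0$ and to $0$ as $x\to\infty$. So once $R$ has left $(\theta,1/\theta)$, the outcome is decided up to an error that is small with $\theta$. Until then $R$ depends continuously on $A$ and $x_\pm$. This proves (iii).

The level line can follow any prescribed route to the boundary with positive probability \cite[Lemmas~2.3 and~2.5]{MW}. Hence $v_\mu$ lies in $(0,1)$ and is strictly decreasing. If $\mu<\mu'$, then using the drift $\mu$ instead of $\mu'$ for a short initial time makes $R$ strictly larger with positive probability. Hence $v_\mu<v_{\mu'}$.
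\end{proof}

\section{The conformal geometry of a state}\label{sec:geometry}

The percolation lives in $P$, while the CLE lives in $O$. We now compare their conformal structures. Write $d(w)=\operatorname{dist}(w,\partial P)$. A \emph{chart} is a conformal map $\varphi$ from $\HH$ onto a component $D$ of $O$. For $w=\varphi(x+iy)$, the \emph{frame at $w$} is the conformal map $\Psi_w\colon P\to\HH$ with $\Psi_w(w)=i$ and $(\Psi_w\circ\varphi)'(x+iy)>0$.

\begin{lemma}\label{lem:layer}
As $d(w)/\eps\to\infty$, uniformly over states and for the spherical metric:
\begin{enumerate}[(i)]
\item the map $z\mapsto\Psi_w(\varphi(x+yz))$ converges to the identity uniformly on $\HH$;
\item the images under $\Psi_w$ of the other components of $O$ have uniformly small diameters.
\end{enumerate}
\end{lemma}

\begin{proof}
Map $P$ to $\D$ with $w\mapsto0$, and let $U$ be the image of $D$. By \eqref{eq:beurling}, each point of $\partial U$ is joined to $\partial\D$, outside the image of $O$, by a connected set of diameter at most $\theta=C(\eps/d(w))^{1/2}$. So the normalized map $f\colon\D\to U$ tends to the identity locally uniformly.

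Let $\zeta\in\partial\D$ and $s>0$. By Wolff's lemma \cite[Section~2.2]{Po}, some circular crosscut of $\D$ centered at $\zeta$, with radius in $(s,\sqrt s)$, has an image of length at most $C|\log s|^{-1/2}$. The ends of this image can be joined outside $U$ by two of the above sets and a short arc of $\partial\D$. Hence $f(B(\zeta,s)\cap\D)$ has diameter at most $C(\theta+|\log s|^{-1/2})$. The convergence is therefore uniform, which is (i).

For (ii), follow a radius of $\D$ until it hits $\partial U$, and continue to $\partial\D$ along one of the small sets. The result avoids the other components. Doing this in every direction confines each of them to a set of diameter $O(\theta)$.
\end{proof}

Fix a large constant $M_1$, and then a constant $\Lambda$ so large that the errors in Lemma~\ref{lem:layer} are negligible below whenever $d(w)\ge\Lambda\eps$. In a state with tip $a$, we call $w$ \emph{good} if
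\[
d(w)=\Lambda\eps\qquad\text{and}\qquad|\Psi_w(a)|\le1/10.
\]
A \emph{marked state} is a state with a tip, a chart $\varphi$ and a good point of the form $\varphi(ir)$. The number $r$ measures the lattice scale near the tip. We need two ways of changing scale.

\smallskip\noindent\emph{Going down.} Suppose that $w'=\varphi(iy)$ satisfies $d(w')\ge\Lambda\eps$ and $|\Psi_{w'}(a)|\le1/100$. Follow the hyperbolic geodesic of $P$ from $w'$ to $a$, until the first point $w$ with $d(w)=\Lambda\eps$. This path stays in $O$, so $w=\varphi(x+ir)$ for some $x$ and $r$. Lemma~\ref{lem:layer} at $w'$ gives $|x|\le y$ and $r\le 2y$. The point $w$ is good. Indeed, if $r/y$ is bounded below, the two frames nearly differ by the obvious affine map, and the claim is elementary. If $r/y$ is small, Lemma~\ref{lem:layer} at $w$ shows that $\Psi_w(w')$ is near $\infty$. Then $\Psi_w(a)$, which is at the opposite end of the geodesic, is near $0$.

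\smallskip\noindent\emph{Going up.} Suppose that $w'=\varphi(iy)$, that $d(w')/\eps$ is large, and that $w^*\in D$ has $|\varphi^{-1}(w^*)|/y$ small. Then $\Psi_{w'}(w^*)$ is near $0$, by Lemma~\ref{lem:layer}. So is $\Psi_{w'}(z)$, for every $z$ such that the geodesic of $P$ from $w'$ to $z$ passes within a bounded hyperbolic distance of $w^*$.

\begin{lemma}\label{lem:block}
Let $w$ be a good point. With probability bounded below, $\Psi_w(\gamma)$ reaches height $2/5$ before it reaches the unit semicircle.
\end{lemma}

\begin{proof}
By \cite[Corollary~4.18]{Po}, there are geodesics of $P$ from $w$ to $\Psi_w^{-1}([0.4,0.6])$ and to $\Psi_w^{-1}([-0.6,-0.4])$ with Euclidean length at most $C\Lambda\eps$. Start each at height $1/2$ in the frame. Follow it by lattice edges until it first comes within distance $10\eps$ of $\partial P$, and then reach $\partial P$ by lattice edges within distance $20\eps$. By \eqref{eq:beurling}, the two lattice paths stay close to the geodesics in the frame, and so they are disjoint.

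These paths contain a bounded number of lattice points. By Lemma~\ref{lem:empty}, with probability bounded below no obstacle meets them, the right one is white and the left one is black. The exploration cannot cross them.
\end{proof}

\section{The exploration has a bounded drift}\label{sec:drift}

\subsection{One step}
Consider a marked state with good point $w=\varphi(ir)$. Call a hole of $D$ \emph{large} if its preimage under $\varphi$ leaves $B(0,3r)$. A \emph{step} consists in running $\gamma$ until $\Psi_w(\gamma)$ reaches the unit semicircle or $\gamma$ touches a large hole $H$. In the chart, the part of the curve in $D$ stays in $B(0,2r)$. So $H$ is an obstacle, by \eqref{eq:beurling}.

Let $K\subset\HH$ be the hull generated in the chart by the curve and all the holes that it touches. If there is no large hole, put $J=0$. Otherwise let $J$ be the image under $g_K$ of the end of $\partial H$ at the contact point. We take the end on the right of $H$ if $H$ is black, and on the left if it is white. This end is the new tip.

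We now mark the new state. Let $\varphi_1=\varphi\circ g_K^{-1}(\cdot+J)$. Let $y\ge M_1r$ be minimal such that $w'=\varphi_1(iy)$ is at distance at least $\Lambda\eps$ from the new boundary. If there is no such $y$, we stop. We claim that the new tip is within $1/100$ of $0$ in the frame at $w'$. If $H$ was touched, this follows from Lemma~\ref{lem:layer}, applied to points that approach the tip along $\partial H$. Otherwise everything explored lies in $\{|\Psi_w|\le4\}$, and we go up with $w^*=\Psi_w^{-1}(10i)$.

Going down from $w'$ gives a good point $\varphi_1(x+ir')$, and the new chart is $\varphi_1(\cdot+x)$. If $y>M_1r$, this point is $w'$ itself and $x=0$. So in all cases
\begin{equation}\label{eq:recenter}
|x|\le M_1r.
\end{equation}

\begin{lemma}\label{lem:step}
There are constants $M_0$ and $C$ such that every step can be coupled with a random variable $e$, equal to $\varnothing$ or to a bubble, with the following properties.
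\begin{enumerate}[(i)]
\item On bubbles, the law of $e$ is $\ell\,N(\,\cdot\cap\{\rad\ge M_0r\})$, for a number $\ell\in[r/C,Cr]$.
\item If $e=\varnothing$, then $\rad K+|J|\le Cr$.
\item Otherwise a large hole $H$ is touched, and it has the color of $e$. The Hausdorff distance between $\varphi^{-1}(H)$ and $K(e)$ is at most $Cr$, and $|J-\xi(e)|\le Cr$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r=1$ and identify $P$ with $\HH$ by the frame. Condition on the lattice colors and on the holes outside $D$.

\emph{A deterministic set.} Let $D_0$ be obtained from $D$ by removing a hull that lies in $B(0,3)$ in the chart, and consider a colored $\CLE_4$ in $D_0$. Let $V\subset B(0,3/2)$ be a connected open set in the frame plane, not contained in $D_0$. We find the holes that meet $V$ by using level lines.

Given $D_j$, let $g_j\colon D_j\to\HH$ be its normalized map in the chart. Let $U_j$ be the component of $D_j\setminus\overline V$ that is unbounded in the chart. Choose a half-disc of $\HH$ disjoint from $g_j(U_j)$, whose radius $s_j$ is at least half of the largest possible. Run the zero level line from its center until it leaves the half-disc. Remove it and the holes that it touches to get $D_{j+1}$. Stop as soon as a large hole is found. Every hole that is found either meets $\overline V$ or is disjoint from $U_j$.

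Suppose that no large hole is ever found. The total capacity is then bounded. Stage $j$ adds a capacity of order $s_j^2$ with probability bounded below, so $s_j\to0$. Let $D_\infty$ be the Carath\'eodory limit of the $D_j$. We claim that $V\cap D_\infty=\varnothing$. Otherwise $V$ contains a point of $\partial D_\infty$. Take $z\in D_\infty$ very close to it. For large $j$, a Brownian motion from $z$ leaves $D_j$ before it hits $U_j$ with probability close to one. Since $g_j(U_j)$ is connected and unbounded, it avoids the half-disc with center $\operatorname{Re}g_j(z)$ and radius $\operatorname{Im}g_j(z)$. But $\operatorname{Im}g_j(z)$ is bounded below, which contradicts $s_j\to0$.

It follows that in this case every hole that meets $V$ lies outside $D_\infty$, and none of them is large. Thus, if a large hole meets $V$, the procedure finds a large hole that meets $\overline V$.

By Proposition~\ref{prop:msw}, the bubbles traced in this procedure form a Poisson point process with intensity $dt\otimes N$, stopped at a stopping time. If $M_0$ is large, \eqref{eq:gK} shows that a bubble of radius at least $M_0$ comes from a large hole, and so ends the procedure. By the compensation formula, the law of such a bubble is $N(\,\cdot\cap\{\rad\ge M_0\})$ multiplied by the expected duration.

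\emph{The curve.} Let $V_1$ be a disc centered at the tip. Obtain $V_{i+1}$ from $V_i$ by adding a disc centered at the point where $\gamma$ first leaves $V_i$. The radii are independent and uniform in $(\theta,2\theta)$, so that almost surely every hole that meets $\overline{V_i}$ also meets $V_i$. Stop when a large hole meets $V_i$, or when $\gamma$ reaches the unit semicircle within $V_i$. This takes a bounded number of stages, since the centers are $\theta$-separated.

The center of each new disc is determined by the holes revealed before. The restriction property therefore lets us apply the above procedure at each stage. Let $e^\theta$ be the bubble of radius at least $M_0$ found in this way, if there is one. After averaging over the conditioning, it has the law in (i), with $\ell^\theta$ the expected total duration. Since this law has mass at most one, $\ell^\theta\le C$.

Only finitely many large holes meet $B(0,2)$ in the chart. So with probability tending to one as $\theta\to0$, the discs meet no large hole other than $H$. Work on this event, and suppose that $H$ is touched. It is then found when the hull is some $K^*\subset B(0,3)$. Its bubble $e$ has $K(e)=g_{K^*}(\varphi^{-1}(H))-x^*$ with $|x^*|\le C$, which gives the Hausdorff bound.

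Suppose that $H$ is black. Both $K$ and the hull generated by $K^*$ and $H$ consist of $H$ and of parts inside $B(0,3)$. In each of them, the boundary between the right end of $\partial H$ and the point $4$ has bounded harmonic measure from infinity. The images of $4$ under the two normalized maps differ by at most a constant times the harmonic measure of $B(0,3)$ from infinity. So $|J-\xi(e)|\le C$. The white case is symmetric. This proves (iii), and also (ii) in the case where $H$ is touched but $\rad e<M_0$.

\emph{The lower bound.} On the event of Lemma~\ref{lem:block}, either $K$ has height at least $1/4$ or a large hole is touched. The probability that some hole crosses from $B(0,2)$ to $\partial B(0,3)$ while staying below height $h$ tends to $0$ with $h$. So, with probability bounded below, the total capacity of the traced bubbles is bounded below. By the compensation formula, $\ell^\theta N(\min(\hcap,1))$ is bounded below, and the integral is finite.

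Finally, take a subsequential limit in law of $(K,H,J,e^\theta)$ as $\theta\to0$.
\end{proof}

\subsection{Many steps}
Iterate the step, writing $\varphi_n,r_n,K_n,e_n,\ell_n$ for the objects above. Each $e_n$ is sampled from its conditional law given step $n$. Then $\varphi_{n+1}^{-1}\circ\varphi_n=g_{K_n}-J_n$, where $J_n$ now includes the shift in \eqref{eq:recenter}. With $\xi(\varnothing)=0$, put
\[
L_n=\sum_{j<n}\ell_j,\qquad A_n=\sum_{j<n}\big(J_j-\xi(e_j)\big).
\]
By Lemma~\ref{lem:step} and \eqref{eq:recenter}, there is a constant $C_0$ such that
\begin{equation}\label{eq:lip}
|A_{n+1}-A_n|\le C_0\,(L_{n+1}-L_n).
\end{equation}

A sequence of marked states, indexed by $k$, is \emph{fine} if $r\to0$ and $\eps/|\varphi'(i)|\to0$. Going up shows that the tip then tends to $0$ in the frame at $\varphi(i)$. We translate this frame so that the tip is exactly at $0$, and use it to identify $P$ with $\HH$. Conversely, suppose that we are given states and conformal maps $\phi\colon\HH\to P$ that send $0$ to the tip, with $\eps/|\phi'(i)|\to0$. Going down from $\phi(i)$ turns them into a fine sequence.

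Let $G_n$ be the conformal map from the percolation domain after $n$ steps onto $\HH$ that sends the tip to $0$ and satisfies $G_n(z)=z+O(1)$ at infinity.

\begin{proposition}\label{prop:limit}
For a fine sequence, attach step $n$ to the time $L_n$. Along a subsequence, $(e_n,A_n,G_n)$ converges in law to the bubbles, the drift $A$ and the maps $F_t$ of a chain as in Section~\ref{sec:sle}, where $A$ is adapted and $C_0$-Lipschitz. On bounded time intervals, the images under $G_n$ of the parts of $\gamma$ drawn during step $n$ tend uniformly to $\{0\}$ in probability.
\end{proposition}

\begin{proof}
Stop when the radius of the total hull in the initial chart exceeds $M$. Until then, Koebe's distortion theorem gives $d(\varphi_n(iy))\ge c_My^2|\varphi_0'(i)|$ for $y\le1$. By induction, the marking procedure never stops and
\begin{equation}\label{eq:small}
r_n\le C_M\big(\eps/|\varphi_0'(i)|\big)^{1/2}\to0 .
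\end{equation}

The compensator of the point process of the $(L_n,e_n)$ with $\rad e_n>\delta$ therefore converges to $dt\otimes N$ restricted to $\{\rad>\delta\}$. So the point process converges to a Poisson point process, and its increments are asymptotically independent of the past \cite[Chapter~VIII]{JS}. By \eqref{eq:lip} we may assume that $A$ converges jointly with it. The limit is adapted.

By the symmetry of $N$, the sums of $\xi(e_n)1_{\{\rad e_n\le\delta\}}$ form a martingale. Its variance at time $t$ is at most $C\delta t$. The sum of $(\rad K_n)^2$ up to time $t$, over the steps with no bubble of radius greater than $\delta$, has mean at most $C(\delta+o(1))t$. The radius of the total hull is at most a constant times $\max_n|\sum_{j<n}J_j|+(\sum(\rad K_n)^2)^{1/2}$. It is therefore tight, and we can let $M\to\infty$. Lemma~\ref{lem:stable} now shows that $\varphi_n^{-1}\circ\varphi_0$ converges to $F_t$.

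It remains to pass from the charts to $P$. By Lemma~\ref{lem:layer}, the frame at $\varphi_n(i)$ is uniformly close to $\varphi_n^{-1}$. Going up with $w^*=\varphi_n(ir_n)$ shows that, in this frame, the tip and the half-disc used in step $n$ are near $0$. Hence the hull in $P$ stays bounded. The frame and $G_n$ differ by a M\"obius map. Comparing them far from the hull shows that this map is nearly a translation, and comparing them at the tip shows that it is nearly the identity.
\end{proof}

\section{Crossing probabilities}\label{sec:crossing}

\subsection{Small gaps are closed}
Proposition~\ref{prop:limit} shows that $\gamma$ comes close to the boundary. We need to know that it really reaches it.

\begin{lemma}\label{lem:close}
There are $\alpha>0$ and $C$ such that, for every fine sequence, all $x_k\to x\ge0$ with $x_k>0$, and all $s>0$,
\[
\limsup_{k\to\infty}\P\big[\gamma\text{ leaves }B(0,s)\text{ before it reaches }[x_k,\infty)\big]\le C(x/s)^\alpha .
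\]
The same holds on the left side.
\end{lemma}

\begin{proof}
Let $X$ denote the current image of $x_k$ when the current domain is mapped to $\HH$ as above, and let $w$ be the preimage of $iX$. We set $X=0$ once $\gamma$ has reached $[x_k,\infty)$.

\emph{Rounds.} In a round we run $\gamma$ until $X$ has been multiplied by $\theta$ or less, or until the curve leaves $B(0,MX)$ in the coordinates at the start of the round. In the latter case the round fails. Let $q>0$. By Proposition~\ref{prop:limit} and Lemma~\ref{lem:compare}(i), there is $M=M(q)$ such that, for each $\theta$, the probability of failure is at most $q$ whenever $d(w)\ge M'\eps$, with $M'=M'(q,\theta)$.

Let $Z$ be the radius of the hull of the round, and $X'$ the new value of $X$. On failure, $X'\le CZ$. By \eqref{eq:tail} and the Cauchy--Schwarz inequality, for $\alpha\le\alpha_0/4$,
\[
\E[(Z/X)^\alpha]\le CM^\alpha,\qquad \E[(X'/X)^\alpha]\le\theta^\alpha+CM^\alpha\sqrt q .
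\]
Choose $q$ small, then $\alpha\le1/\log M$, and then $\theta$, so that the second bound is at most $1/2$.

Perform rounds as long as $d(w)\ge M'\eps$. The total hull has radius at most $C\sum Z$, and $\E\sum Z^\alpha\le Cx_k^\alpha$. So it stays in $B(0,s/2)$, except with probability $C(x_k/s)^\alpha$. If there are infinitely many rounds, then $X\to0$, and by continuity $\gamma$ reaches $[x_k,\infty)$.

\emph{Trials.} Suppose that the rounds end with $d(w)<M'\eps$. By \cite[Corollary~4.18]{Po}, a crosscut of Euclidean length at most $CM'\eps$ joins the preimages of $[-2X,-X]$ and $[X,2X]$. Surround it in the plane by a lattice circuit of comparable size. By Lemma~\ref{lem:empty}, with probability at least some $q'>0$, no obstacle meets the circuit and all its lattice points in the domain are black.

The circuit then contains a black path from the black arc to $[x_k,\infty)$ which separates the tip from infinity. By \eqref{eq:beurling}, its image lies in $B(0,h_k)$ for a deterministic sequence $h_k\to0$. So with probability at least $q'$, the curve reaches $[x_k,\infty)$ before it leaves $B(0,h_k)$ in the current coordinates.

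If it does not, then $X$ and the radius of the added hull tend to $0$ in probability, by \eqref{eq:tail}, and we start the rounds again. Any fixed number $j$ of repetitions adds a hull whose radius tends to $0$ in probability. All $j$ trials fail with probability at most $(1-q')^j$. The proof on the left side is the same with the colors exchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biased}]
Lemma~\ref{lem:step} holds for $\beta>0$, with $N$ replaced by the measure that has the same shapes and an independent biased color. To see this, run the level lines in its proof with auxiliary fair colors, and then give $e$ the true color of $H$. That color has played no role before the end of the step.

By reflection symmetry of the shapes and by scaling, the conditional mean of $\xi(e_n)1_{\{\rad e_n\le\delta\}}$ is now a positive constant times
\[
\beta\,\ell_n\log\big(\delta/(M_0r_n)\big).
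\]
By \eqref{eq:small}, its ratio to $\ell_n$ tends to infinity. The other estimates in the proof of Proposition~\ref{prop:limit} are unchanged. So $\sum J_n$ increases to any given level in a time that tends to $0$, up to fluctuations that tend to $0$. Meanwhile $\sum(\rad K_n)^2\to0$.

The maps $G_n$ are therefore asymptotically translations. The image of any given point $x_+>0$ becomes arbitrarily small while the hull stays close to $[0,x_+]$. This is the only input from Proposition~\ref{prop:limit} that was used for the right side in Lemma~\ref{lem:close}, so that part of the lemma still holds. Applying it when the image of $x_+$ is small, we see that $\gamma$ reaches $[x_+,\infty)$ before $(-\infty,x_-]$ with probability tending to one, for every $x_-<0$.
\end{proof}

\subsection{Continuity in the domain}
We return to $\beta=0$. A state with four arcs is described by a conformal map $\psi\colon\D\to P$ and a quadruple $\zeta$ of points of $\partial\D$. We write $u(Q)$ for the probability of a black crossing of such a quad $Q$. We write $Q_k\to(\psi,\zeta)$ if the scales $\eps_k$ tend to $0$, the maps converge locally uniformly to a univalent map $\psi$, and the marked points converge to distinct points $\zeta$. No condition is placed on the sets $O$.

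Map the quad to $\HH$, with $I_1=(x_-,0)$, $I_2=(0,x_+)$ and $I_3=(x_+,\infty)$. Its \emph{ratio} is $x_+/|x_-|$. This is a function of the conformal modulus, so it does not depend on the corner used.

\begin{lemma}\label{lem:robust}
Let $Q_k\to(\psi,\zeta)$.
\begin{enumerate}[(i)]
\item Along a subsequence as in Proposition~\ref{prop:limit}, $u(Q_k)\to\P[R\to0]$.
\item With probability tending to one as $k\to\infty$ and then $\theta\to0$, there is a crossing of one color that stays at distance $\theta$, measured in $\D$, from both arcs of the other color.
\end{enumerate}
\end{lemma}

\begin{proof}
Explore until the ratio leaves $(\theta',1/\theta')$. By Lemma~\ref{lem:close}, the short arc next to the tip is then closed off nearby, with high probability when $\theta'$ is small. This gives (i).

Until this stopping time, the limiting hull stays at a positive distance from $I_3$. So, with high probability, if there is a white crossing then there is one that stays away from $I_3$. By symmetry the same holds for each of the four arcs.

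Now remove from $Q_k$ the $\theta$-neighborhood of $I_1$ and the holes that meet it, and color the new boundary black. The removed holes are small. So by the statement for $I_1$, a white crossing is destroyed only with small probability. What remains is a state, and its conformal map is close to the original one near $I_3$. The statement for $I_3$ holds along every convergent sequence of quads, hence uniformly for these states. It gives a white crossing that stays away from both $I_1$ and $I_3$. The black case is the same.
\end{proof}

\begin{proposition}\label{prop:continuity}
Every sequence $\eps_k\to0$ has a subsequence along which there is a continuous function $U$ such that $u(Q_k)\to U(\psi,\zeta)$ whenever $Q_k$ has scale $\eps_k$ and $Q_k\to(\psi,\zeta)$.
\end{proposition}

\begin{proof}
It suffices to show that $u(Q_k)-u(Q_k')\to0$ for any two sequences with the same scales and the same limit. The result then follows by a diagonal extraction over a countable dense set of pairs $(\psi,\zeta)$.

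Let $Q_k''$ be the fresh quad in $\psi(s_k\D)$ with corners $\psi(s_k\zeta)$. We let $s_k\to1$ so slowly that this domain lies in the sets $O$ of both $Q_k$ and $Q_k'$, and that the three disc coordinates are uniformly close on it. Couple $Q_k$ and $Q_k''$ by using the same loop soup and the same lattice colors.

The holes of $Q_k$ that leave $Q_k''$ are small and near the boundary, with probability tending to one. Its other holes are also holes of $Q_k''$. So for each $\theta$, with probability tending to one, the two configurations agree at distance $\theta/2$ from $\partial\D$.

Apply Lemma~\ref{lem:robust}(ii) to both quads. If the two crossings had different colors, they would intersect, and they could do so only where the configurations agree. This is impossible. Hence $u(Q_k)-u(Q_k'')\to0$, and the same holds for $Q_k'$.
\end{proof}

\section{The drift is constant}\label{sec:constant}

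\begin{proposition}\label{prop:constant}
There is a number $\mu=\mu(p,m)$ such that $A_t=\mu t$ for every limit in Proposition~\ref{prop:limit}.
\end{proposition}

We call a sequence of states or quads \emph{normalized} if the derivatives of the conformal maps at the base point stay bounded away from $0$ and $\infty$. Every sequence can be normalized by a dilation. After lattice translations, a normalized sequence of conformal maps is relatively compact, by Koebe's theorem.

\subsection{Crossings control the drift}

\begin{lemma}\label{lem:lebesgue}
Fix scales $\eps_k\to0$ and $\mu\in\R$. Suppose that $\limsup u(Q_k)\le v_\mu(1)$ for all normalized sequences of quads of ratio $1$ at these scales. Then $A'\le\mu$ for every limit of a normalized fine sequence at these scales. The same holds with the inequalities reversed and $\liminf$ in place of $\limsup$.
\end{lemma}

\begin{proof}
Fix $t$ and $\delta>0$. At time $t$, mark the two boundary points whose images are $\pm\delta$. The resulting quad has ratio $1$. By the hypothesis and Lemma~\ref{lem:robust}(i), in the limit the conditional probability given the past that the right point is swallowed first is at most $v_\mu(1)$.

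For almost every $t$, the function $A$ is almost surely differentiable at $t$. Its derivative $A'_t$ is then determined by the past. Rescale space and time after $t$ by $1/\delta$. The bubbles keep their law and are independent of the past, while the drift converges to $s\mapsto A_t's$. By Lemma~\ref{lem:compare}(iii), the conditional probability tends to $v_{A_t'}(1)$ as $\delta\to0$. Strict monotonicity gives $A_t'\le\mu$.
\end{proof}

By Lemmas~\ref{lem:compare} and~\ref{lem:robust}, every limit of $u(Q_k)$ along a convergent sequence of quads of ratio $1$ lies between $v_{-C_0}(1)$ and $v_{C_0}(1)$. Consider the supremum of these limits over all choices of scales and quads. It is attained, by compactness and a diagonal argument. \emph{We define $\mu$ by writing this maximum as $v_\mu(1)$.} By Lemma~\ref{lem:lebesgue}, every limit of a fine sequence satisfies $A'\le\mu$.

\subsection{A strong maximum principle}
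Let $V(Q)$ be the value of $v_\mu$ at the ratio of $Q$.

\begin{lemma}\label{lem:maximum}
There is a sequence of scales $\eps_k'\to0$ along which $u(Q_k)\to V(\psi,\zeta)$ whenever $Q_k\to(\psi,\zeta)$.
\end{lemma}

\begin{proof}
Take scales $\eps_k$ along which the maximum is attained, and pass to a subsequence as in Proposition~\ref{prop:continuity}. Since $A'\le\mu$, we have $U\le V$. The set $\mathcal E=\{U=V\}$ is closed and not empty.

\emph{Adding a bubble.} Let $Q\in\mathcal E$. Explore a sequence of quads converging to $Q$ from one of its corners, and take a limit. Let $Q_t$ be the quad that remains at time $t$. Let $\tau$ be the minimum of $s$ and the exit time of $R$ from $(\theta,1/\theta)$, where $\theta$ is small and is chosen so that the discrete exit times converge. Conditional crossing probabilities form a martingale, so Proposition~\ref{prop:continuity} gives $U(Q)=\E\,U(Q_\tau)$. With Lemma~\ref{lem:compare}(ii),
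\[
V(Q)=U(Q)=\E\,U(Q_\tau)\le\E\,V(Q_\tau)\le V(Q).
\]
Thus $Q_\tau\in\mathcal E$ almost surely.

Let $e$ be a bubble in the support of $N$. When $s$ is small, there is a positive probability that a bubble close to $e$ occurs before time $s$ and that the other bubbles have a negligible effect. The drift contributes at most $C_0s$. So $F_\tau$ is arbitrarily close to $f_e$ with positive probability. Since $\mathcal E$ is closed, the quad obtained by attaching $e$ at any corner of $Q$ belongs to $\mathcal E$.

\emph{Moving the corners.} The support of $N$ is invariant under scaling, and it contains bubbles of both colors. Attach in succession $n$ copies of a small bubble $e$, each scaled by $1/n$. By \eqref{eq:gK}, the composition of their maps tends to the translation by $-\xi(e)$. So we can move any corner in either direction without leaving $\mathcal E$. Whether a quad belongs to $\mathcal E$ therefore depends only on its domain.

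\emph{Shrinking the domain.} By alternately moving a corner and attaching a small bubble, we can approximate any Loewner evolution. So $\mathcal E$ is stable under the removal of a slit. Any Jordan domain compactly contained in a given domain is a Carath\'eodory limit of slit domains: the slit runs to its boundary and then almost all the way around it. Hence $\mathcal E$ contains all Jordan quads inside some disc. Since $U$ is translation invariant, $\mathcal E$ contains all Jordan quads of sufficiently small diameter.

Now put $\eps_k'=\eps_k/h_k$, where $h_k\to0$ slowly. A quad $Q$ at scale $\eps_k'$ has the same crossing probability as $h_kQ$ at scale $\eps_k$. So we can arrange that the crossing probabilities converge to $V$ for a countable dense family of Jordan quads. Proposition~\ref{prop:continuity} extends this to all convergent sequences.
\end{proof}

\subsection{From one sequence of scales to all}

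\begin{proof}[Proof of Proposition~\ref{prop:constant}]
By Lemmas~\ref{lem:lebesgue} and~\ref{lem:maximum}, $A_t=\mu t$ for all normalized fine sequences at the scales $\eps_k'$. We cut an arbitrary exploration into pieces of this kind.

Fix $k$. Given a marked state at any scale $\eps$, let $y\ge r$ be minimal such that $y|\varphi'(iy)|=\eps/\eps_k'$, if there is such a $y$. A \emph{block} consists of the steps from this state until $L$ has increased by at least $y$, or the next $r_n$ exceeds $y$, or the marking procedure stops. By \eqref{eq:lip}, the increments over a block satisfy $|\Delta A|+\Delta L\le Cy$.

Use the chart $\varphi(y\,\cdot)$ and dilate the plane by $\eps_k'/\eps$. This gives a normalized marked state at scale $\eps_k'$. By Koebe's theorem, $r/y\le C\sqrt{\eps_k'}$. So any choice of one such state for each $k$ is a normalized fine sequence. By bounded convergence,
\[
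\E[\Delta L]/y\to1\qquad\text{and}\qquad\E[\Delta A]/y\to\mu
\]
as $k\to\infty$, uniformly over marked states. Given $\theta>0$, we can therefore fix $k$ so that every block satisfies
\[
\E[\Delta L]\ge y/2,\qquad \big|\E[\Delta A-\mu\Delta L]\big|\le\theta\,\E[\Delta L].
\]

Now take an arbitrary fine sequence and divide its steps into consecutive blocks. Stop when the hull or the time exceeds $M$. As in \eqref{eq:small}, the numbers $y$ exist and tend to $0$ uniformly. Their sum has bounded mean. The centered sums of the $\Delta A$ and of the $\Delta L$ are martingales with variance at most $C\,\E\sum y^2\to0$. So every limit satisfies $|A_t-\mu t|\le\theta t$. Since $\theta$ is arbitrary, the proof is complete.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{thm:main}}\label{sec:conclusion}

Let $c$ correspond to $\mu$ as in Proposition~\ref{prop:msw}. Part (ii) of the theorem follows from Lemma~\ref{lem:robust}(i) and Proposition~\ref{prop:constant}, with limit $v_\mu$. A half-turn of the lattice exchanges the two kinds of triangles. Combined with the exchange of colors, it maps the model with parameter $p$ to the model with parameter $1-p$. Hence
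\[
v_{\mu(1-p,m)}(1)=1-v_{\mu(p,m)}(1)=v_{-\mu(p,m)}(1),
\]
which gives $c(1-p,m)=-c(p,m)$. It remains to prove (i).

\subsection{Identification of the joint law}
Identify $(\Omega,a,b)$ with $(\HH,0,\infty)$. Take a subsequential limit in law of $\Gamma$ together with the objects in Proposition~\ref{prop:limit}. The limiting chain has drift $\mu t$. We show that its joint law with $\Gamma$ is the one in Proposition~\ref{prop:msw}.

By Lemma~\ref{lem:step}(iii) and the local finiteness of $\Gamma$, every bubble of the chain, pulled back by $F_{t-}$, is a hole of $\Gamma$ of the same color. The other complementary components of the limiting path will be called \emph{pockets}. A given point $z$ almost surely lies inside one of these holes or in a pocket.

If $z$ lies in a pocket, then $\arg F_t(z)$ tends to $0$ or $\pi$ as $t$ increases to the swallowing time of $z$. The remaining domain, seen from $z$, tends to the pocket. Stop the discrete exploration at the first step $\sigma$ at which $\arg G_n(z)$ leaves $(\theta,\pi-\theta)$. Map the remaining domain to $\HH$, sending $z$ to $i$ and the tip to $0$. The target is then within $O(\theta)$ of $0$.

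By Lemma~\ref{lem:close}, with high probability when $\theta$ is small, the curve separates the target from $z$ before it leaves $B(0,\sqrt\theta)$. By \eqref{eq:tail}, the rest of the curve and the holes that it touches then stay near $0$ with high probability. Two conclusions follow. First, $z$ ends up on the same side as in the limit. Second, the component of $z$ in the complement of $\gamma^\eps$ and its touched holes converges to the pocket of $z$ in the Carath\'eodory sense.

Given the whole discrete exploration, the holes in these components come from independent loop soups. This property passes to Carath\'eodory limits, simultaneously at finitely many points $z$. So, given the limiting chain, $\Gamma$ consists of the traced holes and of independent colored $\CLE_4$'s in the pockets. This is the joint law of Proposition~\ref{prop:msw}.

In particular, the limiting chain is a function of $\Gamma$, namely the exploration along $\eta_c$. Since $\Gamma$ does not depend on $\eps$, the joint convergence in law is convergence in probability. This proves the statement about the side of a given point.

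\subsection{Hausdorff convergence}
Every neighborhood of an interior point of $\eta_c$ contains points on both sides of $\eta_c$. So $\gamma^\eps$ comes close to every point of $\eta_c$, with probability tending to one.

Conversely, let $x\in\overline\Omega\setminus\eta_c$. The touched holes accumulate only on $\eta_c$. So $x$ has a neighborhood in $\Omega$ whose part $W$ outside these holes is either empty or contained in one pocket. We can choose $W$ at a positive distance from $\eta_c$, and bounded by at most one arc of $\partial\Omega$ or of a hole. The curve $\gamma^\eps$ does not enter the interior of an obstacle, so only $W$ matters.

Take $z$ in this pocket and $\sigma$ as above. Up to the limit of the time $\sigma$, the set $F_t(W)$ stays away from $0$. The same holds for $G_n(W)$, because the convergence of the maps extends to the fixed boundary arc by Schwarz reflection. By the last statement of Proposition~\ref{prop:limit}, $\gamma^\eps$ avoids $W$ before step $\sigma$. After step $\sigma$ it stays, with high probability, in a region that is small as seen from $z$ and is located at the point where the pocket is closed. This region also avoids $W$.

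Finitely many such neighborhoods cover the points at a given distance from $\eta_c$. This completes the proof. \qed

\section{Comments}

The function $p\mapsto\mu(p,m)$ is nondecreasing, because crossing events are increasing. We expect that it is strictly increasing, and that every level line $\eta_c$ arises for some $(p,m)$. We have not proved either statement.

The assumption $\kappa=4$ enters through \eqref{eq:lip}. For $\kappa<4$, a step of size $r$ should use a local time of order $r^{8/\kappa-1}$, which is much smaller than its displacement. One then expects a single critical value of $p$ for each $\beta$. Convergence at this value to the interfaces of \cite{MSW} would require a rate in the averaging of Section~\ref{sec:constant}, which our argument does not provide.

\end{document}
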